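\documentclass[11pt,reqno]{amsart}
\usepackage[left=2.9cm,right=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dif}{\,\textup{d}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[Stable harmonic maps without stationarity]{Regularity of stable harmonic maps to spheres\\ without stationarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weakly harmonic maps to spheres can be discontinuous everywhere, and the regularity theory of stable maps has so far assumed stationarity. We show that stability can replace this assumption. In every domain dimension, a weakly harmonic map of finite Morse index to the round $k$-sphere is stationary when $k\geqslant13$. Its singular set therefore has codimension at least 7, which is sharp. For every $k\geqslant3$, such a map is smooth away from a closed set of codimension greater than 2. We also prove that, on a closed $n$-manifold with $3\leqslant n\leqslant\min\{k,6\}$, the index of a stationary harmonic map is comparable to its $n$-energy.
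\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $M$ be a smooth Riemannian manifold of dimension $n\geqslant3$, and let $\Sp^k$ be the unit sphere of $\R^{k+1}$. A map $u\in W^{1,2}_{\rm loc}(M,\Sp^k)$ is \textbf{weakly harmonic} if it solves
$$\Delta u+|\nabla u|^2u=0$$
in the sense of distributions. It is \textbf{stable} if the second variation of its energy is nonnegative, and \textbf{stationary} if it is also critical under deformations of the domain. We write $\sing u$ for the complement of the largest open set on which $u$ is smooth.

The equation alone gives no regularity: T. Rivi\`ere \cite{Riv} constructed weakly harmonic maps to spheres that are nowhere continuous. For maps that are both stable and stationary, X. Li \cite{Li} recently completed the work of R. Schoen and K. Uhlenbeck \cite{SU84} and of F. Lin and C. Wang \cite{LW}, and obtained the sharp bound
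\begin{equation}\label{eq:Li}
\dim_{\Hau}\sing u\leqslant n-\min\{k+1,7\},\qquad k\geqslant3.
\end{equation}
Stationarity is basic to this theory. It supplies the monotonicity formula, on which the $\epsilon$-regularity theorem, the homogeneity of tangent maps and the dimension reduction all rest.

Our main result says that, for all but finitely many target spheres, stationarity is a consequence of stability. There is no restriction on the dimension of the domain.

\begin{thm}\label{thm:1}
Let $k\geqslant13$ and let $u\in W^{1,2}_{\rm loc}(M,\Sp^k)$ be a weakly harmonic map that is stable or, more generally, has finite Morse index. Then $u$ is stationary. Consequently $u$ is smooth if $n\leqslant6$, and in general
$$\dim_{\Hau}\sing u\leqslant n-7.$$
\end{thm}

The dimension bound is attained by the minimizing map $x\mapsto(x/|x|,0)$ on $\R^7$ and its products with Euclidean factors \cite{SU84}.

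Some condition on $k$ is needed. If $\varphi$ is a M\"obius transformation of $\Sp^2$ other than a rotation, then $\varphi(x/|x|)$ is weakly harmonic on $\R^3$ but not stationary \cite{BCL}. It is stable, because $\varphi$ minimizes the energy in its homotopy class.

For the remaining spheres we can still rule out the behavior found by Rivi\`ere.

\begin{thm}\label{thm:2}
Let $k\geqslant3$. There is $q=q(n,k)>2$ such that every weakly harmonic map $u\in W^{1,2}_{\rm loc}(M,\Sp^k)$ of finite Morse index lies in $W^{1,q}_{\rm loc}$ and satisfies $\Hau^{n-q}(\sing u)=0$.
\end{thm}

We do not prove the sharp bound \eqref{eq:Li} without stationarity when $3\leqslant k\leqslant12$. We have no reason to think that the number $13$ is optimal.

Finally, in the dimensions where \eqref{eq:Li} gives smoothness, we determine the index up to a constant factor.

\begin{thm}\label{thm:3}
Let $M$ be closed and connected, with $3\leqslant n\leqslant\min\{k,6\}$. Let $u:M\to\Sp^k$ be weakly harmonic, and if $k\leqslant12$ assume that $u$ is stationary. Then $u$ is smooth if and only if it has finite index. Moreover, for a constant $C=C(M,k)$,
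$$C^{-1}(1+\ind u)\leqslant1+\int_M|\nabla u|^n\leqslant C(1+\ind u).$$
\end{thm}

No energy bound is assumed. When $n=k$ and $M$ is oriented, it follows that $|\deg u|\leqslant C(1+\ind u)$. The range of $n$ is the natural one: in every larger dimension there are minimizing cones, which have index zero and infinite $n$-energy near the vertex.

\subsection{History and related results}
Partial regularity was proved for minimizers by R. Schoen and K. Uhlenbeck \cite{SU82}, and for stationary maps by L. C. Evans \cite{Ev} and F. Bethuel \cite{Be}. W. Jiang, C. Li and W. Yu \cite{JLY} recently constructed stationary harmonic maps whose singular set has dimension $n-2$. So for general targets stationarity does not give even the dimension bound of Theorem \ref{thm:2}.

The study of stable stationary maps goes back to M. Hong and C. Wang \cite{HW} and D. Hsu \cite{Hsu}. Besides \cite{LW,Li}, recent contributions include the work of J. Krantz \cite{Kr} on Lie group targets and of X. Li \cite{Li2} on generic boundary data. M. Karpukhin and D. Stern \cite{KS} applied this theory to min-max harmonic maps. All of these regularity results concern stationary maps.

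The result closest to Theorem \ref{thm:1} is due to D. Vinokurov \cite{Vi}. He shows that a weakly harmonic map is locally minimizing if the scalar operator $-\Delta-|\nabla u|^2$ has finite index. This amounts to finite index as a map to $\Sp^\infty$, and is a stronger hypothesis than ours. For example, the minimizer $x/|x|$ from $\R^{k+1}$ to $\Sp^k$ violates it when $k\leqslant5$. Stability in $\Sp^k$ gives the scalar inequality only with the factor $(k-2)/k$, and the comparison argument is then unavailable. For semilinear equations, X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra \cite{CFRS} also obtain regularity of weak solutions from stability, by different methods.

Theorem \ref{thm:3} is in the spirit of A. Song's index estimates for minimal hypersurfaces \cite{So}, where the area is assumed bounded. Its first inequality is a direct consequence of the Cwikel--Lieb--Rozenblum bound.

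\subsection{Sketch of the proofs}
The test fields in \cite{Li} are conformal fields of $\Sp^k$, corrected by Killing fields built from the average of $u$ over the link of a cone. We use the same fields, with the average replaced by an arbitrary smooth function $a$. For constant $a$ they give a Caccioppoli inequality. Theorem \ref{thm:2} then follows by classical arguments \cite{Gi}, much as for minimizers in \cite{HKL}.

For Theorem \ref{thm:1} it is enough to show that $u\in H^{3/2}_{\rm loc}$. Indeed, this gives $\nabla u\in L^3_{\rm loc}$, and the equation can then be multiplied by $\nabla u$. The situation resembles the positive part of Onsager's conjecture \cite{CET}. We cannot use the Bochner formula, since nothing is known yet about second derivatives near the singular set. Instead we let $a=e^{t\Delta}u$ be the linear heat evolution of $u$, and put
$$y=u-a,\qquad\psi=\langle u,y\rangle.$$
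Ignoring cutoffs, the three quantities
$$\cA=\int|\nabla u|^2\psi,\qquad\cP=\int|\nabla y|^2,\qquad\cR=\frac1t\int|y|^2$$
are Fourier multipliers applied to the energy of $u$. For $\cA$ this is a consequence of the equation.

Stability is used twice. First, the test function $\sqrt\psi$ nearly saturates the scalar stability inequality. As in the method of R. Schoen, L. Simon and S. T. Yau \cite{SSY}, this forces a Kato inequality to be almost an equality: the part $\zeta$ of $\nabla y$ orthogonal to $y$ satisfies $\int|\zeta|^2\leqslant4\cA/k$. Second, the corrected conformal fields bound $\cA$ by the cubic term $\int\psi\langle\nabla u,\nabla a\rangle$.

The constraint $|u|=1$ controls the cubic term pointwise by $\zeta$ and $\nabla a$. In turn, $\nabla a$ obeys the reverse Poincar\'e inequality of the heat semigroup, whose constant does not depend on $n$. The outcome is a linear inequality between $\cA$, $\cP$ and $\cR$. Integrated against $t^{-3/2}\dif t$, it bounds the $H^{3/2}$ norm when $k\geqslant13$.

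For Theorem \ref{thm:3}, we show that an annulus on which $u$ is stable carries bounded $n$-energy, whatever the ratio of its radii. We then apply the decomposition of A. Grigor'yan, Y. Netrusov and S. T. Yau \cite{GNY} to the measure $|\nabla u|^n$.

\subsection{Organization of the paper}
Section \ref{s:pre} contains the stability inequalities, the heat semigroup estimates and the results we quote. Theorems \ref{thm:2}, \ref{thm:1} and \ref{thm:3} are proved in Sections \ref{s:partial}, \ref{s:stat} and \ref{s:index} respectively. Appendix \ref{s:app} treats an integral in one variable.

\section{Preliminaries}\label{s:pre}
Throughout, $V=|\nabla u|^2$, and integrals are taken with respect to the Riemannian volume.

\subsection{Stable weakly harmonic maps to spheres}
For an open set $\Omega\subset M$, let $\mathcal X(\Omega)$ be the space of bounded $W^{1,2}$ maps $\Omega\to\R^{k+1}$ with compact support. The map $u$ is weakly harmonic in $\Omega$ when
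\begin{equation}\label{eq:weak}
\int\langle\nabla u,\nabla X\rangle=\int V\langle u,X\rangle\quad\text{for all }X\in\mathcal X(\Omega).
\end{equation}

\begin{defn}
Let $u$ be weakly harmonic in $\Omega$.
\begin{enumerate}
\item The \textbf{index} of $u$ in $\Omega$ is the supremum of the dimensions of the subspaces of $\{X\in\mathcal X(\Omega):\langle X,u\rangle=0\text{ a.e.}\}$ on which
$$I_u(X)=\int\big(|\nabla X|^2-V|X|^2\big)$$
is negative definite. We call $u$ \textbf{stable} in $\Omega$ if this index is zero.
\item We call $u$ \textbf{stationary} if the tensor $Vg-2\langle du,du\rangle$ is divergence free in the sense of distributions, where $g$ is the metric of $M$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:local}
Let $u$ be weakly harmonic near $x$. If $u$ is stable in $B_r(x)\setminus\{x\}$, then it is stable in $B_r(x)$. If $u$ has finite index near $x$, then it is stable in some ball about $x$.
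\end{lem}
\begin{proof}
Let $\chi_\delta$ vanish on $B_\delta(x)$, equal $1$ outside $B_{2\delta}(x)$, and satisfy $|\nabla\chi_\delta|\leqslant2/\delta$. For bounded $X$ we have $I_u(\chi_\delta X)\to I_u(X)$, since $n\geqslant3$. This proves the first claim. It also shows that, if $u$ is unstable in every ball about $x$, then it is unstable in infinitely many disjoint annuli.
\end{proof}

\begin{prop}\label{prop:stab}
Let $u$ be stable in $\Omega$. For $z\in\mathcal X(\Omega)$ and $p=\langle z,u\rangle$,
\begin{equation}\label{eq:vector}
(k-1)\int\big(|\nabla p|^2-Vp^2\big)+\int|\nabla z|^2\geqslant0.
\end{equation}
In particular, every bounded $f\in W^{1,2}(\Omega)$ with compact support satisfies
\begin{equation}\label{eq:scalar}
\frac{k-2}{k}\int Vf^2\leqslant\int|\nabla f|^2.
\end{equation}
\end{prop}
\begin{proof}
Let $e_1,\dots,e_{k+1}$ be the standard basis and put $X_j=pe_j-u^jz$. Then $\langle X_j,u\rangle=0$. Using $|u|=1$ and $\langle u,\nabla u\rangle=0$, we find
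$$\sum_j|X_j|^2=(k-1)p^2+|z|^2,\qquad\sum_j|\nabla X_j|^2=(k-1)|\nabla p|^2+V|z|^2+|\nabla z|^2.$$
Summing $I_u(X_j)\geqslant0$ gives \eqref{eq:vector}. The choice $z=fu$ gives the classical inequality \eqref{eq:scalar}.
\end{proof}

\begin{prop}\label{prop:key}
Let $u$ be stable in $\Omega$, let $a:\Omega\to\R^{k+1}$ be smooth, and let $\phi\in C_c^\infty(\Omega)$. Put $y=u-a$ and $\psi=\langle u,y\rangle=1-\langle u,a\rangle$. Then
$$\int\phi^2V\psi\leqslant\frac1{k-1}\int|\nabla(\phi y)|^2+\int|\nabla\phi|^2\psi^2+\int\phi^2\psi\big(2\langle\nabla u,\nabla a\rangle+\langle u,\Delta a\rangle\big).$$
\end{prop}
\begin{proof}
Take $X=\phi^2\psi a$ in \eqref{eq:weak}. Substitute $\langle a,\nabla u\rangle=-\nabla\psi-\langle u,\nabla a\rangle$, and integrate the term containing $\langle u,\nabla a\rangle$ by parts. This gives
$$\int\phi^2V\psi(1-\psi)=-\int\nabla(\phi^2\psi)\cdot\nabla\psi+\int\phi^2\psi\big(2\langle\nabla u,\nabla a\rangle+\langle u,\Delta a\rangle\big).$$
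We have $\nabla(\phi^2\psi)\cdot\nabla\psi=|\nabla(\phi\psi)|^2-|\nabla\phi|^2\psi^2$. Now apply \eqref{eq:vector} with $z=\phi y$, for which $p=\phi\psi$.
\end{proof}

\subsection{The heat semigroup}
In this subsection $M$ is closed and connected, with $\operatorname{Ric}\geqslant-K$ for some $K\geqslant0$. Let $H_t=e^{t\Delta}$. We use the Bakry--\'Emery estimate $|\nabla H_tf|\leqslant e^{Kt}H_t|\nabla f|$; see \cite{BGL}. The first inequality below is the usual reverse Poincar\'e inequality.

\begin{lem}\label{lem:heat}
Let $u\in W^{1,2}(M,\Sp^k)$ be any non-constant map. For $t>0$ put $a=a_t=H_tu$ and $\sigma=1-|a|^2$. Then $\sigma>0$ and
\begin{align}
2t|\nabla a|^2&\leqslant e^{2Kt}\sigma,\label{eq:revP}\\
|\nabla\sqrt\sigma|^2&\leqslant e^{2Kt}\big(H_tV-|\nabla a|^2+K\sigma\big).\label{eq:sigma}
\end{align}
\end{lem}
\begin{proof}
The heat kernel is positive, so $\sigma>0$. Differentiating $H_{t-s}|a_s|^2$ in $s$ gives
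$$\sigma=2\int_0^tH_{t-s}|\nabla a_s|^2\dif s.$$
Since $|\nabla a_t|^2\leqslant e^{2Kt}H_{t-s}|\nabla a_s|^2$, we obtain \eqref{eq:revP}. The same formula and the Cauchy--Schwarz inequality give
$$|\nabla\sigma|\leqslant4e^{Kt}\int_0^tH_{t-s}\big(|\nabla a_s||\nabla^2a_s|\big)\dif s\leqslant2e^{Kt}\sqrt\sigma\Big(2\int_0^tH_{t-s}|\nabla^2a_s|^2\dif s\Big)^{1/2}.$$
Differentiating $H_{t-s}|\nabla a_s|^2$ and using the Bochner formula, we get
$$2\int_0^tH_{t-s}|\nabla^2a_s|^2\dif s\leqslant H_tV-|\nabla a_t|^2+K\sigma.$$
This proves \eqref{eq:sigma}.
\end{proof}

\subsection{Results from the literature}\label{ss:quoted}
Besides standard elliptic theory, we use the following facts.
\begin{enumerate}
\item[(a)] A stable stationary harmonic map to $\Sp^k$, $k\geqslant3$, satisfies \eqref{eq:Li}. In particular it is smooth if $n\leqslant\min\{k,6\}$ \cite{SU84,LW,Li}.
\item[(b)] Continuous weakly harmonic maps are smooth. If $u$ is smooth and harmonic on a small ball $B_r$, and $r^{2-n}\int_{B_r}V$ is below a fixed threshold, then $|\nabla u|\leqslant C/r$ on $B_{r/2}$ \cite{Sch}.
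\item[(c)] Let $M$ be closed and $0\leqslant W\in L^{n/2}(M)$. Then $-\Delta-W$ has at most $C(M)\int(1+W)^{n/2}$ negative eigenvalues. This is the Cwikel--Lieb--Rozenblum bound; see \cite{LY}.
\item[(d)] For an annulus $A=\{r\leqslant d(\cdot,x)<R\}$ with $r\geqslant0$, write $2A=\{r/2\leqslant d(\cdot,x)<2R\}$. Let $M$ be closed and connected, let $\nu$ be a finite non-atomic measure on $M$, and let $j\geqslant1$. Then there are annuli $A_1,\dots,A_j$ such that the $2A_i$ are disjoint and $\nu(A_i)\geqslant c(M)\nu(M)/j$ \cite{GNY}.
\end{enumerate}

\section{Partial regularity, when $k\geqslant3$}\label{s:partial}
We work in balls small enough that the metric is uniformly close to the Euclidean one after rescaling. Write $D(x,r)$ for the mean value of $|u-\bar u|^2$ on $B_r(x)$, where $\bar u$ is the mean value of $u$ on that ball.

\begin{prop}\label{prop:cacc}
Let $k\geqslant3$ and let $u$ be weakly harmonic and stable in $B_r(x)$. Then
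\begin{equation}\label{eq:cacc}
r^{2-n}\int_{B_{r/2}(x)}V\leqslant CD(x,r).
\end{equation}
\end{prop}
\begin{proof}
Let $a\in\Sp^k$ be a point nearest to $\bar u$. Then $y=u-a$ satisfies $|y|\leqslant2|u-\bar u|$. For $\phi\in C_c^\infty(B_r(x))$ put $G=\int|\nabla\phi|^2|y|^2$. Taking $X=\phi^2y$ in \eqref{eq:weak} gives
$$\int|\nabla(\phi y)|^2=\int\phi^2V\psi+G.$$
Since $a$ is constant and $\psi^2\leqslant|y|^2$, Proposition \ref{prop:key} now yields $(k-2)\int\phi^2V\psi\leqslant kG$. Hence $\int|\nabla(\phi y)|^2\leqslant4G$, and a standard choice of $\phi$ gives \eqref{eq:cacc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Lemma \ref{lem:local} we may assume that $u$ is stable. Combining \eqref{eq:cacc} with the Sobolev--Poincar\'e inequality gives a reverse H\"older inequality for $|\nabla u|$. Gehring's lemma \cite{Gi} then provides $q\in(2,n)$ such that
\begin{equation}\label{eq:Lq}
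r^{q-n}\int_{B_{r/4}(x)}|\nabla u|^q\leqslant C
\end{equation}
whenever $u$ is stable in $B_r(x)$.

Next we prove $\epsilon$-regularity. Rescale so that $r=1$, and put $D=D(x,1)$. Let $h$ be the harmonic function on $B_{1/2}(x)$ with the boundary values of $u$. By \eqref{eq:cacc},
$$\|\nabla h\|_{L^2}^2+\|\nabla(u-h)\|_{L^2}^2\leqslant CD,\qquad\|\Delta(u-h)\|_{L^1}\leqslant CD.$$
Thus $\|u-h\|_{L^1}\leqslant CD$ and $\|u-h\|_{L^{2n/(n-2)}}\leqslant C\sqrt D$. Interpolating, $\|u-h\|_{L^2}^2\leqslant CD^{1+\kappa}$ with $\kappa=2/(n+2)$. The interior gradient estimate for $h$ now gives
$$D(x,\tau)\leqslant C\tau^2D+C\tau^{-n}D^{1+\kappa}\quad\text{for }\tau\leqslant1/4.$$
Choosing first $\tau$ and then $\epsilon$ small, we see that $D(x,r)<\epsilon$ implies $D(x,\tau r)\leqslant D(x,r)/2$. The hypothesis $D(x,r)<\epsilon$ is open in $x$. By iteration and Campanato's criterion, $u$ is H\"older continuous near $x$, and hence smooth there.

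So at a singular point $D(x,r)\geqslant\epsilon$ for all small $r$. By the Poincar\'e and H\"older inequalities, $r^{q-n}\int_{B_r(x)}|\nabla u|^q\geqslant c>0$ for all small $r$. Since $|\nabla u|^q$ is locally integrable, the set of such points has zero $\Hau^{n-q}$ measure.
\end{proof}

\section{Stationarity, when $k\geqslant13$}\label{s:stat}
Theorem \ref{thm:1} will follow from the next statement, whose proof does not use Section \ref{s:partial}.

\begin{thm}\label{thm:H32}
Let $k\geqslant13$. A stable weakly harmonic map to $\Sp^k$ belongs to $H^{3/2}_{\rm loc}$.
\end{thm}

\subsection{Reduction to a closed manifold}
The statement is local. Fix a small geodesic ball $B$ in which $u$ is stable. We may assume that $u$ is not constant on $B$. Double $\overline B$, give the double a smooth metric that agrees with the original one on $B$, and extend $u$ by reflection.

We may therefore assume that $M$ is closed, that $u\in W^{1,2}(M,\Sp^k)$, and that $u$ is weakly harmonic and stable in $B$. Fix $\phi\in C_c^\infty(B)$. In this section $0<t\leqslant1$, and constants may depend on $u$, $\phi$, $k$ and $M$, but not on $t$.

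Put
$$a=H_tu,\qquad y=u-a,\qquad\psi=\langle u,y\rangle,\qquad\sigma=1-|a|^2.$$
For fixed $t$ the map $a$ is smooth and $\max|a|<1$, so $\psi$ and $|y|$ are bounded away from zero. We have
\begin{equation}\label{eq:alg}
2\psi=|y|^2+\sigma,\qquad\psi\leqslant|y|.
\end{equation}
By the spectral theorem, $\int\psi=\int\langle u,u-H_tu\rangle\leqslant t\int V$. Hence
\begin{equation}\label{eq:small}
\int\big(\psi+\psi^2+|y|^2+\sigma\big)=O(t).
\end{equation}
In view of the identity
\begin{equation}\label{eq:cut}
\int|\nabla(\phi f)|^2=\int\phi^2|\nabla f|^2-\int|f|^2\phi\Delta\phi,
\end{equation}
the cutoff can be moved across the gradient at a cost $O(t)$ when $f=y$ or $f=\sqrt\psi$.

Define
$$\cA=\int\phi^2V\psi,\qquad\cP=\int\phi^2|\nabla y|^2,\qquad\cR=\frac1t\int\phi^2|y|^2.$$
Taking $X=\phi^2y$ in \eqref{eq:weak} gives
\begin{equation}\label{eq:A}
\cA=\int\langle\nabla u,\nabla(\phi^2y)\rangle.
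\end{equation}

Expand $v=\phi u$ in an orthonormal basis of eigenfunctions of $-\Delta$, with eigenvalues $\lambda_j$ and coefficients $v_j\in\R^{k+1}$. Put $m_j=\lambda_j|v_j|^2$, so that $\sum m_j<\infty$. Our goal is to prove
$$\sum_j\sqrt{\lambda_j}\,m_j<\infty.$$
With sums taken over $\lambda_j>0$, set
$$A=\sum_j(1-e^{-t\lambda_j})m_j,\qquad P=\sum_j(1-e^{-t\lambda_j})^2m_j,\qquad R=\sum_j\frac{(1-e^{-t\lambda_j})^2}{t\lambda_j}m_j.$$
Then $P\leqslant A$ and $R\leqslant A$, and $A$ is increasing in $t$. All errors will be measured by
$$\cE=t+\sqrt{tA}.$$

\begin{lem}\label{lem:spec}
We have $\|\phi y\|_{L^2}=O(\cE)$, and
$$\cA=A+O(\cE),\qquad\cP=P+O(\cE),\qquad\cR=R+O(\cE).$$
\end{lem}
\begin{proof}
Write $\phi y=w+c$, where $w=v-H_tv$ and $c=H_tv-\phi a$. Then
$$\|w\|_{L^2}^2=tR,\qquad\|\nabla w\|_{L^2}^2=P,\qquad\int\langle\nabla v,\nabla w\rangle=A.$$
By Duhamel's formula,
$$c=\int_0^tH_{t-s}F_s\dif s,\qquad F_s=2\nabla\phi\cdot\nabla a_s+a_s\Delta\phi,\qquad\|F_s\|_{L^2}\leqslant C.$$
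Thus $\|c\|_{L^2}\leqslant Ct$ and $\|\nabla c\|_{L^2}\leqslant C\sqrt t$. Together with \eqref{eq:cut}, this proves the claims about $\phi y$, $\cP$ and $\cR$.

Integrating by parts in \eqref{eq:A}, we get
$$\cA=\int\langle\nabla v,\nabla(\phi y)\rangle+\int\langle\phi y,F_0\rangle=A+\int\langle\nabla v,\nabla c\rangle+O(\cE).$$
Since $xe^{-2x}\leqslant1-e^{-x}$, we have $\|\Delta H_\tau v\|_{L^2}^2\leqslant A(t)/\tau$ for $0<\tau\leqslant t$. Therefore
$$\Big|\int\langle\nabla v,\nabla c\rangle\Big|\leqslant C\int_0^t\|\Delta H_\tau v\|_{L^2}\dif\tau\leqslant C\sqrt{tA}.\qedhere$$
\end{proof}

\subsection{The angular derivative}
Let $\zeta$ be the part of $\nabla y$ orthogonal to $y$:
$$\zeta=\nabla y-\frac{y}{|y|}\otimes\nabla|y|,\qquad|\zeta|^2=|\nabla y|^2-\big|\nabla|y|\big|^2.$$

\begin{lem}\label{lem:zeta}
We have $\displaystyle\int\phi^2|\zeta|^2\leqslant\frac4k\cA+O(\cE)$.
\end{lem}
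\begin{proof}
Apply \eqref{eq:scalar} to $f=\phi\sqrt{2\psi}$. By \eqref{eq:alg} and the Cauchy--Schwarz inequality,
$$|\nabla\sqrt{2\psi}|^2\leqslant\big|\nabla|y|\big|^2+|\nabla\sqrt\sigma|^2.$$
Hence
\begin{equation}\label{eq:z1}
\frac{2(k-2)}k\cA\leqslant\cP-\int\phi^2|\zeta|^2+\int\phi^2|\nabla\sqrt\sigma|^2+O(t).
\end{equation}
Since $|H_t\phi^2-\phi^2|\leqslant Ct$, we have $\int\phi^2H_tV=\int\phi^2V+O(t)$. So \eqref{eq:sigma} gives
$$\int\phi^2|\nabla\sqrt\sigma|^2\leqslant\int\phi^2\big(V-|\nabla a|^2\big)+O(t)=2\int\phi^2\langle\nabla u,\nabla y\rangle-\cP+O(t).$$
By \eqref{eq:A}, the integral $\int\phi^2\langle\nabla u,\nabla y\rangle$ differs from $\cA$ by at most $C\|\phi y\|_{L^2}=O(\cE)$. Substituting in \eqref{eq:z1} proves the lemma.
\end{proof}

The next inequality uses only the constraint $|u|=1$ and \eqref{eq:revP}.

\begin{lem}\label{lem:point}
Almost everywhere,
$$2\psi\langle\nabla u,\nabla a\rangle\leqslant\frac23|\zeta|^2+\frac1t\Big(\psi^2+\frac{13}{12}|y|^2\Big)+C|y|^2.$$
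\end{lem}
\begin{proof}
The cosine of the angle between $u$ and $y$ is $\psi/|y|$. So if $\xi\in\R^{k+1}$ is orthogonal to $u$, its projection to $y^\perp$ has length at least $\psi|\xi|/|y|$. Apply this to the partial derivatives of $u=a+y$. The projection of $\nabla y$ to $y^\perp$ is $\zeta$, and therefore
$$\psi|\nabla u|\leqslant|y|\big(|\nabla a|+|\zeta|\big).$$
It follows that
$$2\psi\langle\nabla u,\nabla a\rangle\leqslant2|y||\nabla a|^2+2|y||\nabla a||\zeta|\leqslant\frac23|\zeta|^2+\Big(2|y|+\frac32|y|^2\Big)|\nabla a|^2.$$
By \eqref{eq:revP} and \eqref{eq:alg}, $t|\nabla a|^2\leqslant e^{2Kt}(\psi-|y|^2/2)$. Moreover,
$$\Big(2|y|+\frac32|y|^2\Big)\Big(\psi-\frac{|y|^2}2\Big)=2\psi|y|+|y|^2\Big(\frac32\psi-|y|-\frac34|y|^2\Big).$$
Since $\psi\leqslant|y|$, the last bracket is at most $|y|/2-3|y|^2/4\leqslant1/12$. Finally, $2\psi|y|\leqslant\psi^2+|y|^2$ and $e^{2Kt}\leqslant1+Ct$.
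\end{proof}

\subsection{Integration over scales}
\begin{proof}[Proof of Theorem \ref{thm:H32}]
Let $S(t)=\int\phi^2\psi^2$. Since $\partial_ta=\Delta a$, we have $\langle u,\Delta a\rangle=-\partial_t\psi$. Proposition \ref{prop:key}, together with \eqref{eq:small} and \eqref{eq:cut}, thus gives
$$\cA-\frac{\cP}{k-1}+\frac12S'\leqslant2\int\phi^2\psi\langle\nabla u,\nabla a\rangle+O(t).$$
By Lemmas \ref{lem:zeta} and \ref{lem:point},
\begin{equation}\label{eq:m1}
\Big(1-\frac8{3k}\Big)\cA-\frac{\cP}{k-1}-\frac{13}{12}\cR+\frac12S'-\frac St\leqslant O(\cE).
\end{equation}

To remove $S$, put
$$N(t)=t^{-2}\int\phi^2\big(|y|^2-\psi^2\big)\geqslant0,$$
so that $S=t\cR-t^2N$. By \eqref{eq:A} and \eqref{eq:small},
$$\frac12(t\cR)'=-\int\phi^2\langle y,\Delta a\rangle=\int\langle\nabla u-\nabla y,\nabla(\phi^2y)\rangle=\cA-\cP+O(t).$$
Hence
$$\frac12S'-\frac St=\cA-\cP-\cR-\frac{t^2}2N'+O(t).$$
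Inserting this in \eqref{eq:m1} and using Lemma \ref{lem:spec}, we arrive at
\begin{equation}\label{eq:m2}
\Big(2-\frac8{3k}\Big)A-\frac k{k-1}P-\frac{25}{12}R\leqslant\frac{t^2}2N'+C\big(t+\sqrt{tA}\big).
\end{equation}

For $k\geqslant13$ we have
$$2-\frac8{3k}\geqslant\frac{70}{39}>1.79,\qquad\frac k{k-1}\leqslant\frac{13}{12}.$$
The strict inequality lets us absorb the term $C\sqrt{tA}$ by Young's inequality. So \eqref{eq:m2} implies
\begin{equation}\label{eq:m3}
\sum_j\Phi(t\lambda_j)m_j\leqslant\frac{t^2}2N'+Ct,
\end{equation}
where $\Phi$ is the bounded function
\begin{equation}\label{eq:Phi}
\Phi(x)=1.79(1-e^{-x})-\frac{13}{12}(1-e^{-x})^2-\frac{25}{12}\frac{(1-e^{-x})^2}x.
\end{equation}

Multiply \eqref{eq:m3} by $t^{-3/2}$ and integrate over $[\delta,1]$. Since $N\geqslant0$,
$$\int_\delta^1t^{1/2}N'\dif t=N(1)-\delta^{1/2}N(\delta)-\frac12\int_\delta^1t^{-1/2}N\dif t\leqslant N(1).$$
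With $\Psi(x)=\int_x^\infty\Phi(s)s^{-3/2}\dif s$, we obtain
$$\sum_j\sqrt{\lambda_j}\big(\Psi(\delta\lambda_j)-\Psi(\lambda_j)\big)m_j\leqslant C,$$
where $C$ does not depend on $\delta$. By Lemma \ref{lem:app}, the function $\sqrt x\,\Psi(x)$ is bounded, $\Psi\geqslant0$, and $\Psi(0)>0$. Letting $\delta\to0$ and applying Fatou's lemma gives
$$\Psi(0)\sum_j\sqrt{\lambda_j}\,m_j\leqslant C.$$
Thus $\phi u\in H^{3/2}(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:local}, $u$ is locally stable. So $u\in H^{3/2}_{\rm loc}\cap L^\infty$ by Theorem \ref{thm:H32}.

A Gagliardo--Nirenberg inequality now gives $\nabla u\in L^3_{\rm loc}$; we recall the argument. In a chart, let $f_j$ be the Littlewood--Paley pieces of $f=\phi u$. Then $G^2=\sum_j2^j|\nabla f_j|^2$ is integrable, and
$$|\nabla f_j|\leqslant\min\big\{C2^j\|f\|_{L^\infty},\,2^{-j/2}G\big\}.$$
Summing over $j$ gives $|\nabla f|^3\leqslant C\|f\|_{L^\infty}G^2$.

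Hence $\Delta u=-Vu\in L^{3/2}_{\rm loc}$, and so $u\in W^{2,3/2}_{\rm loc}$. The product rule is valid for functions in $L^3\cap W^{1,3/2}$, and it gives
$$\operatorname{div}\big(Vg-2\langle du,du\rangle\big)=-2\langle\Delta u,du\rangle=2V\langle u,du\rangle=0.$$
So $u$ is stationary. The remaining assertions follow from fact (a) of Section \ref{ss:quoted}, applied in the balls where $u$ is stable.
\end{proof}

\section{Index estimates}\label{s:index}
In this section $M$ is closed and connected, and $3\leqslant n\leqslant\min\{k,6\}$. Fix a small radius $r_0=r_0(M)$. For $r\leqslant r_0$, the metrics $r^{-2}g$ on the balls $B_{2r}(x)$ form a precompact family in $C^\infty$, in normal coordinates.

\begin{lem}\label{lem:annulus}
There is $\Lambda=\Lambda(M,k)\geqslant2$ with the following properties. Let $u:M\to\Sp^k$ be smooth and harmonic, let $x\in M$, and let $r\leqslant r_0$.
\begin{enumerate}
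\item If $u$ is stable in $B_{2r}(x)$, then $|\nabla u|\leqslant\Lambda/r$ on $B_r(x)$.
\item The same bound holds if $u$ is stable only in $B_{2r}(x)\setminus\overline{B_{r/\Lambda}(x)}$.
\end{enumerate}
\end{lem}
\begin{proof}
If (1) fails, we obtain after rescaling stable harmonic maps $u_j$ on $B_2$, for smoothly convergent metrics, with $\sup_{B_1}|\nabla u_j|\to\infty$. By \eqref{eq:Lq}, a subsequence converges weakly in $W^{1,q}_{\rm loc}$ to a map $u$. It also converges strongly in $L^p_{\rm loc}$ for every $p<\infty$.

Testing the equation for $u_j$ with $\phi^2(u_j-u)$ shows that the convergence is strong in $W^{1,2}_{\rm loc}$. So $u$ is weakly harmonic and stationary. It is also stable: if $X$ is tangent along $u$, then the fields $X-\langle X,u_j\rangle u_j$ are uniformly bounded and converge to $X$ in $W^{1,2}$.

By fact (a), $u$ is smooth. So each point of $\overline{B_1}$ is the center of a ball on which $u_j$ has small scaled energy for large $j$. Fact (b) then bounds $|\nabla u_j|$ on $B_1$, a contradiction.

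If (2) fails, we obtain maps $u_j$ as before, which are now stable only in $B_2\setminus\overline{B_{1/j}}$. By (1), a subsequence converges smoothly on $B_2\setminus\{0\}$ to a map $u$ that is stable there. Also by (1), for each $\rho\in(0,1]$ we have $|\nabla u_j|\leqslant C/\rho$ on $\partial B_\rho$ when $j$ is large. Since $u_j$ is smooth, $n\geqslant3$ and $r_0$ is small, the Pohozaev identity gives
$$\int_{B_\rho}|\nabla u_j|^2\leqslant C\rho\int_{\partial B_\rho}|\nabla u_j|^2\leqslant C\rho^{n-2}.$$
Hence the convergence is strong in $W^{1,2}_{\rm loc}(B_2)$, and $u$ is stationary harmonic across the origin. By Lemma \ref{lem:local} it is stable in $B_2$. We conclude as in (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We have $I_u(X)=\sum_i\int(|\nabla X^i|^2-V|X^i|^2)$. So the index of $u$ is at most $k+1$ times the number of negative eigenvalues of $-\Delta-V$. Fact (c) gives the first inequality. In particular, smooth maps have finite index.

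Suppose conversely that $u$ has finite index. Then $u$ is stationary, by hypothesis or by Theorem \ref{thm:1}. It is smooth by Lemma \ref{lem:local} and fact (a).

Apply fact (d) to the measure $\nu=|\nabla u|^n\dif\mathrm{vol}$, with $j=\ind u+1$. The sets $2A_i$ are disjoint, so $u$ is stable in the interior of at least one of them, say $2A$. Since
$$\int_M|\nabla u|^n\leqslant C(1+\ind u)\int_A|\nabla u|^n,$$
it remains to bound the last integral by a constant.

Write $A=\{r\leqslant d<R\}$, where $d$ is the distance to the center, and put $b=\min\{R,r_0\}$. A point of $A$ with $d>0$ is the center of a ball of radius $d/2$ contained in $2A$. So Lemma \ref{lem:annulus}(1) gives
$$|\nabla u|\leqslant\frac C{\min\{d,r_0\}}\quad\text{on }A.$$
This bounds the integral over $A\cap\{d\geqslant b/\Lambda\}$. If $r<b/\Lambda$, then Lemma \ref{lem:annulus}(2) gives $|\nabla u|\leqslant\Lambda/b$ on $\{d<b\}$, which bounds the rest.
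\end{proof}

\appendix
\section{An integral in one variable}\label{s:app}
\begin{lem}\label{lem:app}
Let $\Phi$ be given by \eqref{eq:Phi}, and let $\Psi(x)=\int_x^\infty\Phi(s)s^{-3/2}\dif s$. Then $\Psi$ is continuous and nonnegative on $[0,\infty)$, with $\Psi(0)>0$ and $\sqrt x\,\Psi(x)\leqslant4$.
\end{lem}
\begin{proof}
Continuity follows from $\Phi(s)=O(s)$, and the upper bound from $\Phi\leqslant2$. For $c>0$ we have
$$\int_0^\infty(1-e^{-cs})s^{-3/2}\dif s=2\sqrt{\pi c}.$$
Expanding the square, and integrating by parts in the second case, we get
$$\int_0^\infty\frac{(1-e^{-s})^2}{s^{3/2}}\dif s=2\sqrt\pi(2-\sqrt2),\qquad\int_0^\infty\frac{(1-e^{-s})^2}{s^{5/2}}\dif s=2\sqrt\pi\cdot\frac43(\sqrt2-1).$$
Therefore
$$\frac{\Psi(0)}{2\sqrt\pi}=1.79+\frac{11}{18}-\frac{61}{36}\sqrt2>2.401-2.397>0.$$

The sign of $\Phi(s)$ is that of
$$1.79\frac s{1-e^{-s}}-\frac{13}{12}s-\frac{25}{12}.$$
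This function is convex, because $s/(1-e^{-s})=\frac s2+\frac s2\coth\frac s2$. It is negative at $s=0$ and positive for large $s$. So $\Phi$ changes sign exactly once, from negative to positive. Hence $\Psi$ first increases from $\Psi(0)>0$ and then decreases to $0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{Be} F. Bethuel, On the singular set of stationary harmonic maps, \emph{Manuscripta Math.} 78 (1993).
\bibitem{BCL} H. Brezis, J.-M. Coron and E. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, \emph{Acta Math.} 224 (2020).
\bibitem{CET} P. Constantin, W. E and E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
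\bibitem{Ev} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, \emph{Arch. Rational Mech. Anal.} 116 (1991).
\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.
\bibitem{GNY} A. Grigor'yan, Y. Netrusov and S. T. Yau, Eigenvalues of elliptic operators and geometric applications, \emph{Surveys in Differential Geometry} IX (2004).
\bibitem{HKL} R. Hardt, D. Kinderlehrer and F. Lin, Stable defects of minimizers of constrained variational principles, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988).
\bibitem{HW} M. Hong and C. Wang, On the singular set of stable-stationary harmonic maps, \emph{Calc. Var. Partial Differential Equations} 9 (1999).
\bibitem{Hsu} D. Hsu, An approach to the regularity for stable-stationary harmonic maps, \emph{Proc. Amer. Math. Soc.} 133 (2005).
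\bibitem{JLY} W. Jiang, C. Li and W. Yu, Prescribed singular sets for stationary harmonic maps, arXiv:2609.21443.
\bibitem{KS} M. Karpukhin and D. Stern, Existence of harmonic maps and eigenvalue optimization in higher dimensions, \emph{Invent. Math.} 236 (2024).
\bibitem{Kr} J. Krantz, Partial regularity of stable stationary harmonic maps into compact Lie groups, arXiv:2609.35731.
\bibitem{LY} P. Li and S. T. Yau, On the Schr\"odinger equation and the eigenvalue problem, \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{Li} X. Li, Optimal regularity of stable harmonic maps to spheres, arXiv:2608.20272.
\bibitem{Li2} X. Li, Isolated singularities of harmonic maps with generic boundary data, arXiv:2609.29994.
\bibitem{LW} F. Lin and C. Wang, Stable stationary harmonic maps to spheres, \emph{Acta Math. Sin. (Engl. Ser.)} 22 (2006).
\bibitem{Riv} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, \emph{Acta Math.} 175 (1995).
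\bibitem{Sch} R. Schoen, Analytic aspects of the harmonic map problem, in \emph{Seminar on nonlinear partial differential equations}, Springer, 1984.
\bibitem{SSY} R. Schoen, L. Simon and S. T. Yau, Curvature estimates for minimal hypersurfaces, \emph{Acta Math.} 134 (1975).
\bibitem{SU82} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} 17 (1982).
\bibitem{SU84} R. Schoen and K. Uhlenbeck, Regularity of minimizing harmonic maps into the sphere, \emph{Invent. Math.} 78 (1984).
\bibitem{So} A. Song, Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces, \emph{Duke Math. J.} 172 (2023).
\bibitem{Vi} D. Vinokurov, Maximizing higher eigenvalues in dimensions three and above, arXiv:2506.09328.
\end{thebibliography}
\end{document}
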